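\documentclass[leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\def\R{\mathbb R}
\def\H{{\cal H}}
\def\e{\epsilon}
\def\p{\partial}
\def\bt{\mathbf t}
\def\bm{\mathbf m}
\def\ee{\mathbf e}
\def\spt{\operatorname{spt}}
\numberwithin{equation}{section}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{pro}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{defn}[equation]{Definition}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{rem}[equation]{Remark}
\begin{document}

\begin{center}\Large\textbf{Unique tangent flows for 1-dimensional Brakke flows}\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\bigskip

\centerline{\large\textbf{Abstract.}}

A 1-dimensional integral Brakke flow, in any codimension, has exactly one backward tangent flow at each point of space-time. The tangent flow may be singular, non-compact and of any multiplicity. This settles the question of uniqueness of blow-ups for the curvature flow of networks.

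\setcounter{section}{-1}
\section{Introduction}

Curves and networks that move by their curvature form singularities: loops pinch off, cells vanish, junctions collide. Brakke's weak solutions \cite{Bra78} contain all these evolutions and continue past the singular times.

To describe a singularity, one dilates the flow parabolically around it. By Huisken's monotonicity formula, a subsequence of the dilations converges to a self-similarly shrinking solution, called a tangent flow \cite{Hui90,Ilm95}. The formula does not exclude that another subsequence gives another limit. The picture might, for instance, keep turning slowly as the singular time approaches.

For mean curvature flow, uniqueness has been proved when one tangent flow is smooth, of multiplicity one, and compact \cite{Sch14}, cylindrical \cite{CM15} or asymptotically conical \cite{CS21}. For networks, the closest results that we know treat the static triple junction of multiplicity one \cite{TW16} and compact nondegenerate shrinkers \cite{PP22,PP24}. The general case is posed as an open problem in \cite{MNPS}. Higher multiplicity is a real difficulty here, since it already appears when an immersed plane curve forms a cusp \cite{AV95}. We prove the following.

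\begin{thm}\label{main}
Let $(\mu_t)_{t_*<t<t_0}$ be a 1-dimensional integral Brakke flow in a smooth Riemannian manifold $M$, and let $x_0\in M$. Then the flow has exactly one tangent flow at $(x_0,t_0)$. More precisely, the dilations of $\mu_t$ about $x_0$ by the factor $(t_0-t)^{-1/2}$ converge, as $t\uparrow t_0$, to a single shrinker.
\end{thm}

Tangent flows are considered here for negative times only, and limits are taken as measures, that is, with their multiplicities.

Since Simon's work \cite{Sim83a}, the usual route to such a statement is a \L ojasiewicz inequality for graphs over the limit. Our varifolds are not graphs over the limit. They may have infinitely many junctions, and several sheets may exchange mass along one edge of the limit.

We overcome this with the method that Liang \cite{Lia18} introduced for tangents to stationary 1-varifolds. It has three ingredients. A projection weighted by the square of the Jacobian preserves stationarity. An unwanted first variation can be cancelled by pasting half lines. In the plane, a stationary object is the Hessian of a convex function, a fact that Liang credits to Hirsch. We use them as follows.

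In Section 2 we apply them to a bundle of almost parallel sheets, and find that the ordered heights of the sheets have slopes of bounded variation. In Section 3 we cut a varifold into a bounded number of such bundles. The differential inequality used there goes back to Allard and Almgren \cite{AA76}. In Section 4 we deduce that a varifold which solves the shrinker equation up to an error $\e$ can be replaced, in a ball, by a graph with a bounded number of edges. This costs $O(\e)$ in the balance of forces and $O(\e^2)$ in length.

Section 5 contains the main estimate: the excess of Gaussian length is at most $\e|\log\e|^{-1-\delta}$. Inside the ball we use the finite dimensional \L ojasiewicz inequality. Outside, as in \cite{CM15,CS21}, we follow the ends up to a radius of order $|\log\e|^{1/2}$. The new difficulty is that sheets may join and turn back at that radius. We control this by a variation that spreads the sheets apart and hardly changes the length inside the ball. The exponent $1+\delta>1$ is just enough for convergence, which is proved in Section 6. Section 7 passes from $\R^n$ to manifolds.

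\section{Definitions and preliminaries}

\subsection{Basic notations}

$B(x,r)$ is the open ball in $\R^n$, and $B_r=B(0,r)$. We write $\|\lambda\|$ for the total variation of a measure $\lambda$. We set
\[\rho(r)=e^{-r^2/4},\qquad \rho(x)=\rho(|x|),\qquad \psi(r)=\int_r^\infty\rho(s)\,ds.\]
Constants may always depend on $n$. Graphs may have multiple edges.

\subsection{Varifolds and their slices}

We identify an integral 1-varifold in an open set $\Omega\subset\R^n$ with its weight $\mu$. Its unit tangent, defined up to sign, is $\tau$, and $x^\perp=x-(x\cdot\tau)\tau$.

\begin{defn}
We say that $\mu$ has curvature $H$ in $\Omega$ if $H\in L^2_{loc}(\mu)$ and
\begin{equation}\label{fv}
\int(\tau\cdot\p_\tau X+H\cdot X)\,d\mu=0\quad\mbox{for all }X\in C_c^1(\Omega,\R^n).
\end{equation}
\end{defn}

We use three known facts about such varifolds.

$1^\circ$ $H\cdot\tau=0$ almost everywhere (\cite{Bra78}, 5.8).

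$2^\circ$ The density is at least 1 at every point of $\spt\mu$ (\cite{Sim83}, 17.8). Hence $\spt\mu$ is rectifiable and $\mu\ge\H^1\lfloor\spt\mu$.

$3^\circ$ A sequence with locally bounded mass and $\int|H|^2d\mu$ has a subsequence that converges to an integral varifold (\cite{All72}, 6.4).

Let $u$ be smooth. By the coarea formula, for almost every $c$ the set $\spt\mu\cap\{u=c\}$ is locally finite, the tangent is transversal to $\{u=c\}$ at each of its points, and
\begin{equation}\label{slice}
\int_{\{u<c\}}(\tau\cdot\p_\tau X+H\cdot X)\,d\mu=\sum_j\nu_j\cdot X(a_j).
\end{equation}
Here the $a_j$ are the points of the slice, \emph{repeated according to multiplicity}, and $\nu_j$ is the unit tangent pointing into $\{u>c\}$. We call such a value $c$ regular. Points of slices are always counted in this way.

\begin{defn}
A piece with $N$ ends is a compactly supported integral varifold for which the integral in \eqref{fv} equals $\sum_{j=1}^N\nu_j\cdot X(a_j)$ for all $X\in C^1(\R^n,\R^n)$, with $H\in L^2(\mu)$ and $|\nu_j|=1$.
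\end{defn}

For example, the restriction of $\mu$ to a ball of regular radius, with closure in $\Omega$, is a piece. The next lemma concerns the weighted projection of a piece on a line.

\begin{lem}\label{line}
Let $\mu$ be a piece, $|w|=1$, and $m=\sum_j|\nu_j\cdot w|+\|H\|_{L^1}$. Then $\sum_{w\cdot x=c}|\tau\cdot w|\le m$ for almost every $c$. In particular $|\tau\cdot w|\le m$ $\mu$-almost everywhere.
\end{lem}

\begin{proof}
Take $X=\chi(w\cdot x)w$, where $\chi$ approximates the indicator function of $(c,\infty)$. Both claims follow from the coarea formula.
\end{proof}

We shall often slice by spheres. Let $\alpha\in[0,\pi/2]$ be the angle between the tangent line at $x$ and the vector $x$. For regular $r$, let $Q(r)$ be the number of points on $\p B_r$, and let $f(r)=\sum_j\cos\alpha(a_j)$. Let $\bt$ be the image of $\sin^2\!\alpha\,\mu$ under $x\mapsto|x|$. The image of $\mu$ is then $f\,dr+\bt$. Since $\sin^2\!\alpha/\cos\alpha\ge2(1-\cos\alpha)$,
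\begin{equation}\label{tilt}
f\le Q\quad\mbox{and}\quad \bt\ge2(Q-f)\,dr.
\end{equation}
Formula \eqref{slice} with $X=x/|x|$ gives
\begin{equation}\label{flux}
f(r')-f(r)=\int_{r<|x|<r'}\Big(\frac{\sin^2\alpha}{|x|}+H\cdot\frac x{|x|}\Big)d\mu .
\end{equation}
By $1^\circ$, $|H\cdot x|\le|x||H|\sin\alpha$.

\subsection{Brakke flows and shrinkers}

\begin{defn}[cf. \cite{Ton19}]\label{brakke}
A family of Radon measures $(\mu_t)_{t\in I}$ in $\Omega\subset\R^n$ is a 1-dimensional integral Brakke flow with bounded forcing if the following hold.

$1^\circ$ The masses of compact sets are bounded in $t$. For almost every $t$, $\mu_t$ is an integral varifold with curvature $H$, and $H\in L^2_{loc}(d\mu_tdt)$.

$2^\circ$ There is a bounded field $b$, normal to $\tau$, such that for $t_1<t_2$ and $0\le u\in C_c^1(\Omega\times I)$,
\[\Big[\int u\,d\mu_t\Big]_{t_1}^{t_2}\le\int_{t_1}^{t_2}\!\!\int\big((\nabla u-uH)\cdot(H+b)+\p_tu\big)\,d\mu_t\,dt.\]
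\end{defn}

Ordinary Brakke flows correspond to $b=0$. They include the curve shortening flow of immersed curves, and the flow of networks away from their fixed endpoints. Given $(x_0,t_0)$, the rescaled flow is
\[\mu^s(A)=e^{s/2}\mu_{t_0-e^{-s}}(x_0+e^{-s/2}A).\]
If $\mu^s\to\Sigma$ as $s\to\infty$, then every tangent flow at $(x_0,t_0)$ equals $\sqrt{-t}\,\Sigma$ for $t<0$.

The \emph{defect} of a varifold is the normal field $\varphi=H+x^\perp/2$. A \emph{shrinker} is an integral varifold in $\R^n$ with $\varphi=0$. By a \emph{geodesic} we mean a curve with $\varphi=0$, that is, a geodesic of the analytic metric $g=\rho^2|dx|^2$. We write $d_g$ for the distance of $g$.

\subsection{Subanalytic functions}

Subanalytic will mean globally subanalytic. We use the following facts (\cite{DM96}). The class is stable under first order definitions, and so under derivatives, infima and suprema. Every subanalytic family of nonempty sets has a subanalytic selection. A subanalytic function of one variable is, near $0^+$, a convergent Puiseux series. We also need the \L ojasiewicz inequality in the following form.

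\begin{thm}[cf. \cite{Kur98}]\label{loj}
Let $G$ be subanalytic and $C^1$ on a bounded open set. Then there are $\theta,C>0$ such that $|G|\le C|\nabla G|^{1+2\theta}$ at every point where $|G|$ and $|\nabla G|$ are small enough.
\end{thm}

\section{Weighted projection of tubes}

Fix a unit vector $\ee$, and write $x=(t,y)$ with $t=x\cdot\ee$ and $y\in\ee^\perp$. Orient $\tau$ so that $h=\tau\cdot\ee\ge0$. When $h>0$ we write $\tau=h(1,v)$.

\begin{defn}\label{tube}
Let $\mu$ have curvature $H$, and let $J$ be an open interval with $|J|\le1$. A $Q$-tube over $J$ is a bounded open subset $S$ of $\spt\mu$, contained in the slab $J\times\ee^\perp$ and closed in it, such that:

$1^\circ$ for almost every $t\in J$, the slice of $S$ consists of $Q$ points $(t,y_i)$;

$2^\circ$ $h\ge1-\frac1{8Q}$ almost everywhere on $S$, and $\int_S|H|\,d\mu\le\frac18$.
\end{defn}

Note that $\mu\lfloor S$ has curvature $H$ in the slab, and that $|v|\le3/5$ on $S$.

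Let $\gamma\in C^2(\overline J,\ee^\perp)$, let $\xi\in\ee^\perp$ be a unit vector, and set $P(t,y)=(t,\xi\cdot(y-\gamma(t)))$. The \emph{weighted projection} of $S$ is the measure
\[T=P_\sharp\big((DP\,\tau)\otimes(DP\,\tau)\,\mu\lfloor S\big)\]
on $J\times\R$, with values in nonnegative symmetric matrices. For $\gamma=0$ it is the matrix form of the weighted projection of \cite{Lia18}. Testing \eqref{fv} with $DP^{T}(X\circ P)$, we get
\begin{equation}\label{div}
\operatorname{div}T=\lambda=(\lambda_1,\lambda_2):=P_\sharp\big((DP\,H+D^2P(\tau,\tau))\,\mu\lfloor S\big).
\end{equation}
In particular $\|\lambda_1\|\le1/8$.

\begin{pro}\label{heights}
Suppose that $\|\lambda_2\|\le\sigma$, and that $\sum_i|v_i-\gamma'|\le\sigma$ for almost every $t$. Let $z_1(t)\le\dots\le z_Q(t)$ be the numbers $\xi\cdot(y_i-\gamma(t))$ in increasing order. Then each $z_i$ agrees almost everywhere with a $12\sigma$-Lipschitz function whose derivative has total variation at most $24\sigma$.
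\end{pro}

\begin{proof}
It is enough to argue between two regular values $t_1<t_2$. Restrict $T$ to $[t_1,t_2]\times\R$. This adds to its divergence the atoms $\pm h_i(1,\xi\cdot(v_i-\gamma'))$, with sign $+$ over $t_1$ and $-$ over $t_2$.

We cancel the divergence by pasting half lines. If $|\omega|=1$, the measure $\omega\otimes\omega\,\H^1$ on the half line issued from $a$ in the direction $-\omega$ has divergence $-\omega\delta_a$. We add such a half line for each of the $2Q$ atoms, with the weight of the atom. These half lines point away from the strip. We also add the superposition of half lines given by the polar decomposition $\lambda=\omega|\lambda|$.

The sum $\overline T$ is nonnegative, symmetric and divergence free in $\R^2$. Hence there is a convex function $u(t,z)$ with
\[u_{zz}=\overline T_{11},\qquad u_{tz}=-\overline T_{12},\qquad u_{tt}=\overline T_{22}.\]
A half line of unit weight contributes $|\omega_2|$ to the mass of $u_{tt}$ on each horizontal line that it crosses, and $|\omega_1|$ to the mass of $u_{zz}$ on each vertical line that it crosses. So on almost every high enough horizontal line, $u_{tt}$ has mass at most $3\sigma$. For almost every $t\in(t_1,t_2)$, after relabelling,
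\[u_{zz}(t,\cdot)=\sum_ih_i\delta_{z_i(t)}+m_t,\qquad m_t\ge0,\quad\|m_t\|\le\tfrac18 .\]
The asymptotic slopes of a convex function along parallel lines are the same. After subtracting a linear function, we therefore have $|u_t|\le3\sigma$ everywhere and $u_z(t,-\infty)=0$ for all $t$.

It follows that $u_z(t,z_i-)\le i-\frac78$ and $u_z(t,z_i+)\ge i-\frac18$. So for $c\in[i-\frac34,i-\frac14]$, the supremum $u^*(t,c)=\sup_z(cz-u(t,z))$ is attained at $z_i(t)$. Thus
\[z_i(t)=2\big(u^*(t,i-\tfrac14)-u^*(t,i-\tfrac34)\big)\]
for almost every $t$. Each function $u^*(\cdot,c)$ is concave and $3\sigma$-Lipschitz, and the result follows.
\end{proof}

\begin{cor}\label{sheets}
There are Lipschitz maps $y_1,\dots,y_Q:\overline J\to\ee^\perp$, called the sheets of $S$, such that $\mu\lfloor S$ is the sum of the length measures of their graphs.
\end{cor}

\begin{proof}
Take $\gamma=0$ and $\sigma=Q+1$. The ordered projections on a suitable finite set of directions $\xi$ give a bi-Lipschitz embedding of the space of unordered $Q$-tuples (\cite{DS11}, Theorem 2.1 and its proof). So the slices of $S$ agree almost everywhere with a Lipschitz $Q$-valued map. On an interval such a map has a Lipschitz selection (\cite{DS11}, Proposition 1.2). The two measures agree by the area formula.
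\end{proof}

\section{Restriction to flat parts}

A subset of $\spt\mu$ is \emph{$\eta$-flat} if, for some unit vector $\ee$, we have $|\tau-(\tau\cdot\ee)\ee|\le\eta$ almost everywhere on it. An open subset of $\spt\mu$ is \emph{$(K,\eta)$-cut} if, after removing at most $K$ points, it is a disjoint union of at most $K$ open $\eta$-flat sets.

This property passes to open subsets, and to the support of any varifold $\mu'\le\mu$. Moreover, a union of $m$ such sets, each with at most $K$ boundary points in $\spt\mu$, is $(2mK,\eta)$-cut. To see this, remove from each set the closures of the preceding ones.

\begin{pro}\label{cut}
For $N\ge0$ and $\eta>0$ there are $\kappa>0$ and $K$ with the following property. If a piece has at most $N$ ends, lies in a closed ball of radius 1, and satisfies $\|H\|_{L^2}\le\kappa$, then its support is $(K,\eta)$-cut.
\end{pro}

\begin{proof}
We use induction on $N$, and may assume that there are exactly $N$ ends. Paste to $\mu$ the half lines $a_j+\R_+\nu_j$. The new varifold $\tilde\mu$ has a curvature in $\R^n$, which is supported in $\spt\mu$ and has $L^2$ norm at most $\kappa$.

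Call a ball \emph{admissible} if its radius is regular for $\tilde\mu$ and at most 8, and its boundary carries at most $N-1$ points of $\tilde\mu$. If $\kappa$ is small, the induction hypothesis applies, after scaling, to $\tilde\mu$ in every admissible ball. For $N=0$ there is no admissible ball.

Let $d(x)$ be the supremum of the $s$ such that $B(x,s)$ lies in an admissible ball, or $0$ if there is no such $s$. The function $d$ is continuous. Put the origin at a point where it attains its minimum $d_0$ on $\spt\mu$. Then $\spt\mu\subset\overline B_2$. Let $A$ be large. The set $\spt\mu\cap\overline B_{4Ad_0}$ is either the origin or is covered by $CA^n$ balls $B(x,d_0/2)$ with $x\in\spt\mu$, hence by as many admissible balls. So we may assume that $Ad_0<1$, and it remains to treat the region outside $B_{4Ad_0}$.

Take $Q,f,\bt$ for $\tilde\mu$, and set $D=N-f$. Then $D\le N$, $D(\infty)=0$, and $Q\ge N$ almost everywhere on $(d_0,8)$. By \eqref{flux} and Young's inequality,
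\begin{equation}\label{neck}
D(r')-D(r)\le-\int_r^{r'}\frac{d\bt(s)}{2s}+\frac12\int_{r<|x|<r'}|x||H|^2d\tilde\mu .
\end{equation}
On $(d_0,8)$ we have $\bt\ge2D\,dr$ by \eqref{tilt}. Integrating the resulting inequality for $rD(r)$ gives
\[D(r)\le Nd_0/r+r\kappa^2\qquad(d_0<r<8).\]
Letting $r'\to\infty$ in \eqref{neck}, we also get $D\ge-\kappa^2$ and $\int_{Ad_0}^\infty d\bt/s\le C(A^{-1}+\kappa^2)<\log2$.

Where $Q\ge N+1$ we have $\bt\ge dr$. Hence, for each $j\ge0$ with $2^{2-j}\ge Ad_0$, there is a regular radius $s_j\in(2^{2-j},2^{3-j})$ with $Q(s_j)=N$. At these radii
\[0\le D(s_j)\le Cb_j^2,\qquad b_j^2:=d_0/s_j+s_j\kappa^2 .\]
Note that $\sum b_j\le Cb$, where $b=A^{-1/2}+\kappa$. On the annulus between $s_{j+1}$ and $s_j$, \eqref{neck} gives $\int\sin^2\!\alpha/|x|\,d\tilde\mu\le Cb_j^2$, and the mass is at most $Cs_j$. Let $s_*$ be the last $s_j$, or $0$ if $d_0=0$. Then $s_*\le4Ad_0$, and the Cauchy--Schwarz inequality yields
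\[\int_{s_*<|x|<s_0}\frac{\sin\alpha}{|x|}\,d\tilde\mu\le C_1b.\]

By the area formula, each coordinate of $x/|x|$ maps this part of $\spt\tilde\mu$, with its boundary slices, to a set of measure at most $C_1b$. So there is a cubical grid of mesh $2C_1b$ whose walls are missed by $x/|x|$. Its cubes divide this part of $\spt\tilde\mu$ into at most $C(b)$ open sets.

Consider one of them, and let $\ee$ be the direction of one of its points. Between the radii $s_j$ and $s_0$ it is a piece with at most $2N$ ends. Each end is within $Cb$ of $\pm\ee$, because $\sum|\nu_i-a_i/|a_i||^2=2D$ on a slice with $N$ points. Also $\|H\|_{L^1}\le C\kappa$. Lemma \ref{line}, applied to a basis of $\ee^\perp$, shows that the set is $Cb$-flat. We choose $A$ and $\kappa$ so that $Cb\le\eta$.
\end{proof}

\section{Reduction to a finite graph}

In this section $r_*\ge5$ and $\Lambda$ are fixed, and the constants depend on them. We take $\ell>0$ small. In particular, points of $\overline B_{r_*+2}$ at distance at most $2\ell$ are joined by a unique short geodesic, and $d_g^2$ is analytic near the set of such pairs.

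\begin{thm}\label{graph}
Let $\mu$ have a curvature in $B_{r_*+4}$, with mass at most $\Lambda$ and $\|\varphi\|_{L^2}\le\e\le1$. Let $r_0\in[r_*,r_*+1]$ be a regular radius, with slice $(a_j,\nu_j)_{j\le N}$ and $N\le\Lambda$. Then there is a graph with at most $C$ vertices and edges and the following properties. Its vertices are distinct points $z_v\in\overline B_{r_0}$, and they include the $a_j$. Each edge $E$ is the short geodesic between two distinct vertices at distance at most $\ell$. Finally,
\begin{gather}
\Big|\sum_E\mathrm{length}_g(E)-\int_{B_{r_0}}\rho\,d\mu\Big|\le C\e^2,\label{len}\\
\Big|\sum_{E\ni v}\nu_{v,E}+\sum_{j:\,a_j=z_v}\nu_j\Big|\le C\e\quad\mbox{for every }v,\label{bal}
\end{gather}
where $\nu_{v,E}$ is the Euclidean unit tangent at $z_v$ that points into $E$.
\end{thm}

We need two lemmas. In both, $\mu$ is as in the theorem.

\begin{lem}\label{tubes}
After removing at most $C$ points, $\spt\mu\cap B_{r_0}$ is a disjoint union of at most $C$ tubes of diameter at most $\ell$, each with at most $C$ sheets.
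\end{lem}

\begin{proof}
Let $x\in\overline B_{r_0}$. Formula \eqref{flux}, centered at $x$, gives $f\le C$ on $(0,1)$ and $\int_0^1d\bt/s\le C$. Hence $\mu(B(x,r))\le Cr$ for $r\le1$. So $x$ is the center of a ball of regular radius in $(\ell/4,\ell/2)$ with at most $N_0$ boundary points, where $N_0$ does not depend on $\ell$.

Put $Q_0=2N_0+2$ and $\eta^2=1/(8Q_0)$. If $\ell$ is small, then $\int|H|\le1/8$ on each such ball, and Proposition \ref{cut} applies to it after scaling. We cover $\overline B_{r_0}$ by a bounded number of these balls. We obtain a set $\cal X$ of at most $C$ points, containing the $a_j$, such that $\spt\mu\cap B_{r_0}\setminus\cal X$ is a disjoint union of at most $C$ open $\eta$-flat sets. Each of them lies in one of the balls and has its boundary in $\cal X$.

Let $S$ be one of these sets, $\ee$ its direction, and $B$ its ball. Let $J$ be a component of $t(B)\setminus t(\cal X)$. The part of $S$ over $J$ is closed in the slab. By Lemma \ref{line} for $\mu\lfloor B$, its flux $\sum h_i$ is at most $N_0+1$. So its slices have $Q(t)\le Q_0$ points, and $Q(t)-\frac18\le\sum h_i\le Q(t)$. By \eqref{slice}, the flux varies by at most $\frac18$ on $J$. Thus $Q(t)$ is almost everywhere constant, and this part of $S$ is a tube or is empty.

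The remaining points of $S$ lie in finitely many hyperplanes $\{t=c\}$, which carry no mass of $S$. They are therefore endpoints of the sheets given by Corollary \ref{sheets}, and we remove them.
\end{proof}

As a graph over $J$, a geodesic solves a smooth second order equation. Since $\ell$ is small, a geodesic that meets one of our tubes with slope at most $3/5$ is a graph of slope at most 1 over all of $\overline J$. We call a tube \emph{straight} if there is such a geodesic $\gamma$ with
\[|y_i-\gamma|+|y_i'-\gamma'|\le C\e\quad\mbox{almost everywhere, for all }i.\]

\begin{lem}\label{straight}
After removing at most $C$ points, each tube of Lemma \ref{tubes} is a disjoint union of at most $C$ straight tubes.
\end{lem}

\begin{proof}
We use induction on the number $Q$ of sheets. Let $\gamma$ be a geodesic as above, $w(t)$ its unit tangent, and
\[Z_\gamma(t)=\sum_i\big(|\tau_i-w|^2+|y_i-\gamma|^2\big).\]
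The first sum equals $2Q-2w\cdot\sum\tau_i$. By \eqref{slice}, $\sum\tau_i$ is absolutely continuous, with derivative $\sum H_i/h_i$. Since $H_i\cdot\tau_i=0$ and $w'\cdot w=0$,
\[\frac d{dt}\sum_i|\tau_i-w|^2=2\sum_i(\tau_i-w)\cdot(H_i/h_i-w').\]
Now $H=-x^\perp/2+\varphi$, and $\gamma$ has curvature $-x^\perp/2$. So $|H_i/h_i-w'|\le C(Z_\gamma^{1/2}+|\varphi_i|)$, and Gronwall's lemma gives
\begin{equation}\label{energy}
Z_\gamma(t)^{1/2}\le C\big(Z_\gamma(s)^{1/2}+\e\big)\quad\mbox{for almost all }s,t\in J.
\end{equation}

Put $\Delta(t)=\max_{i,j}(|y_i-y_j|+|y_i'-y_j'|)$. If we take for $\gamma$ the geodesic tangent to $y_1$ at $s$, then \eqref{energy} gives $\Delta(t)\le C_2(\Delta(s)+\e)$ for almost all $s,t$. Fix a generic $s$, keep this $\gamma$, and set $\sigma=\Delta(s)$.

If $\sigma\le2C_2\e$, the tube is straight by \eqref{energy}. This covers the case $Q=1$. Otherwise
\begin{equation}\label{spread}
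Z_\gamma^{1/2}\le C\sigma\quad\mbox{and}\quad\Delta\ge\sigma/(2C_2)\quad\mbox{almost everywhere on }J.
\end{equation}
In \eqref{div}, the density of $\lambda_2$ is $\xi\cdot(H_y-\gamma'H_t-h^2\gamma'')$. With $-x^\perp/2$ in place of $H$, this is a Lipschitz function of $(y,v)$ that vanishes at $(\gamma,\gamma')$. Hence $\|\lambda_2\|\le C\sigma$.

We apply Proposition \ref{heights} with $\xi$ running through an orthonormal basis of $\ee^\perp$. Let $\beta>0$ be a small constant. We can cut $J$ at $C/\beta$ points so that, on each remaining open interval $J'$, the derivatives of all the ordered heights oscillate by at most $\beta\sigma$.

Suppose that a gap $k=z_{i+1}-z_i\ge0$ vanishes somewhere in $J'$. Then $\operatorname{ess\,inf}k'\le0\le\operatorname{ess\,sup}k'$ on $J'$. So $|k'|\le2\beta\sigma$ and $k\le2\beta\sigma$ on $J'$. If this happened for all $i$ and all $\xi$ in the basis, we would have $\Delta\le4nQ\beta\sigma$ on $J'$. For small $\beta$ this contradicts \eqref{spread}.

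Hence some gap is positive on all of $J'$. It separates the part of the tube over $J'$ into two tubes with fewer sheets, to which the induction hypothesis applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{graph}]
By the two lemmas, $\mu\lfloor B_{r_0}$ is the sum of at most $C$ sheets of straight tubes. The vertices are the endpoints of these sheets, together with the $a_j$. No vertex lies in a tube, since the tubes are open and disjoint. We replace each sheet $y_i$, defined over $J=(t_1,t_2)$, by the short geodesic $\gamma_i$ with the same endpoints.

The geodesic $\gamma_i$ is a graph of slope at most 1. Let $\gamma$ be the geodesic of the tube, and $k=\gamma_i-\gamma$. Then
\[|k(t_1)|\le C\e,\qquad|k(t_2)-k(t_1)|\le C\e|J|,\qquad|k''|\le C(|k|+|k'|).\]
As $\ell$ is small, it follows that $|k|+|k'|\le C\e$. So $y_i-\gamma_i$ is $O(\e)$ in $W^{1,\infty}$ and vanishes at both ends. Since $\gamma_i$ is a critical point of $\int\rho\sqrt{1+|y'|^2}\,dt$, Taylor's formula gives \eqref{len}.

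For \eqref{bal}, apply \eqref{slice} on $B_{r_0}$ to $X=\chi(|x-z_v|/r)w$, where $w$ is a unit vector and $\chi$ is a cutoff equal to 1 near 0. For small $r$, only the sheets that end at $z_v$ contribute. Orient such a sheet away from $z_v$. Near $z_v$ its tangent is $\nu_{v,E}+O(\e+r)$. The derivative of the cutoff along it has integral $-1$ and bounded $L^1$ norm. So the sheet contributes $-\nu_{v,E}\cdot w+O(\e+r)$. The term containing $H$ tends to 0 with $r$, and \eqref{bal} follows.
\end{proof}

\section{A gradient inequality for the Gaussian length}

\begin{thm}\label{grad}
Given $\Lambda$ and $F_0$, there is $\delta>0$ with the following property. Let $0<\e<\delta$ and $\rho(L)\le\e^3$. Let $\mu$ have a curvature in $B_L$, and put $F=\int_{B_L}\rho\,d\mu$. Suppose that
\[\mu(B_r)\le\Lambda r\quad(1\le r\le L),\qquad\int_{B_L}\rho|\varphi|^2d\mu\le\e^2,\qquad|F-F_0|\le\delta.\]
Then $F-F_0\le\e\,|\log\e|^{-1-\delta}$.
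\end{thm}

We first construct the variation that will spread the ends apart.

\begin{lem}\label{field}
Let $U\subset\R^m$ be open and bounded. Let $G:U\to\R$ and $\omega_1,\dots,\omega_N:U\to S^{n-1}$ be $C^1$ and subanalytic. Then there is $\theta>0$ with the following property. If $\sigma$ is small and $|G(z)|\le\sigma$, there is $\zeta\in\R^m$ with $|\zeta|\le\sigma^\theta$ such that, at the point $z$:

$1^\circ$ $|dG(\zeta)|\le|G|/\sigma$;

$2^\circ$ whenever $|\omega_i-\omega_j|\le\sigma$,
\[\big|\omega_i-\omega_j-\sqrt\sigma\,(d\omega_i-d\omega_j)(\zeta)\big|\le(1-\sqrt\sigma/2)\,|\omega_i-\omega_j|.\]
\end{lem}

\begin{proof}
Let $k(z,\sigma)$ be the infimum of $|\zeta|$ over the vectors that satisfy $1^\circ$ and $2^\circ$, truncated at 1. Let $k(\sigma)$ be its supremum over $\{|G|\le\sigma\}$, or 0 if this set is empty. This function is subanalytic, so it suffices to show that $k(\sigma)\to0$.

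If not, there are $c>0$ and a subanalytic curve $z(\sigma)$ with $|G(z(\sigma))|\le\sigma$ and $k(z(\sigma),\sigma)>c$ for small $\sigma$. The curve is a bounded Puiseux series, so $\zeta=\sigma z'(\sigma)$ tends to 0.

Every Puiseux series $W\not\equiv0$, scalar or vector valued, satisfies $\sigma W'=aW+o(|W|)$, where $a$ is its leading exponent. With $W=G\circ z$, this gives $1^\circ$ for small $\sigma$. Now let $W=(\omega_i-\omega_j)\circ z$. Either $|W|>\sigma$ for all small $\sigma$, or $W\equiv0$, or $a\ge1$. In each case $2^\circ$ holds for small $\sigma$. This contradicts $k>c$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{grad}]
If the theorem fails, there is a sequence of counterexamples with $\delta\to0$. We shall find a subsequence, and fixed constants $C,\theta>0$, for which
\begin{equation}\label{goal}
F-F_0\le C\e\,|\log\e|^{-1-\theta/2}.
\end{equation}
This is a contradiction, because $\e\to0$. We omit the index of the sequence. All estimates are meant for large values of the index, and for regular radii.

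\medskip\noindent\textbf{Step 1: the limit.} A subsequence converges to a shrinker $\Sigma$ with $\int\rho\,d\Sigma=F_0$. Let $\bm$ be the image of $|x||\varphi|^2\mu$ under $x\mapsto|x|$. Then $\int\rho(r)r^{-1}d\bm\le\e^2$, and so $\bm([0,r])\le r\e^2/\rho(r)$. In \eqref{flux} we have $H\cdot x=\varphi\cdot x-\frac12|x|^2\sin^2\alpha$. Since $|\varphi|\sin\alpha\le\sin^2\!\alpha/r+r|\varphi|^2$, we get
\begin{equation}\label{ode}
\Big(\frac r2-\frac2r\Big)\bt-\bm\ \le\ -df\ \le\ \frac r2\,\bt+\bm .
\end{equation}

For $\Sigma$ we have $\bm=0$. So $f$ is nonincreasing for $r\ge4$, and $\int_4^\infty r\,d\bt<\infty$. Let $N$ be the integer part of $\lim f$. If $f>N$ for all large $r$, then $Q\ge N+1$ there, and \eqref{tilt} gives $\bt\ge c\,dr$ for large $r$. This is impossible. Hence there is $r_*\ge5$ such that $f=N$ and $\bt=0$ on $(r_*-1,\infty)$. In particular, the Gaussian length of $\Sigma$ outside $B_r$ is $N\psi(r)$ for $r\ge r_*$.

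We return to $\mu$ and set $D=N-f$. By varifold convergence and \eqref{ode}, $\bt\to0$ and $D\to0$ locally uniformly on $(r_*-1,\infty)$. By \eqref{tilt} we can choose a regular $r_0\in[r_*,r_*+1]$ with $Q(r_0)=N$. Let $(a_j,\nu_j)$ be this slice, and $\omega_j=a_j/r_0$. Then
\[\sum_j|\nu_j-\omega_j|^2=2D(r_0)\ge0.\]
Applying \eqref{fv} and \eqref{slice} to $\rho X$, we obtain, for $X$ with compact support in $B_L$,
\begin{equation}\label{wfv}
\int_{|x|>r_0}\rho\Big(\tau\cdot\p_\tau X-\frac{x\cdot X}2+\varphi\cdot X\Big)d\mu=-\rho(r_0)\sum_j\nu_j\cdot X(a_j).
\end{equation}

\medskip\noindent\textbf{Step 2: the ends.} Define $\overline R$ by $\rho(\overline R)=\e^{3/2}$. Let $R$ be the largest number in $[r_0,\overline R]$ such that $D\le\frac12$ almost everywhere on $[r_0,R]$, and put $p=\rho(R)$. Then $R\to\infty$, $R+3<L$, and
\[R^2=4|\log p|\le6|\log\e|.\]
So any power of $R$ times any positive power of $p+\e$ tends to 0. We use this repeatedly. Also $\bm([0,R+3])\to0$.

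On $[r_0,R]$ we have $Q\ge N$, so $\bt\ge2D\,dr$. Then \eqref{ode} gives $d(r^4\rho^2D)\ge-r^4\rho^2\bm$. We integrate this from $r$ to $R$. We then integrate \eqref{ode} from $r_0$ to $r$, using $D(r_0)\ge0$. The result is
\begin{equation}\label{decay}
\max\big\{D(r),\ \bt([r_0,r])\big\}\le2R^5\Big(\frac{p^2}{\rho(r)^2}+\frac{\e^2}{\rho(r)}\Big)\qquad(r_0\le r<R).
\end{equation}
Since $D\le N$, \eqref{ode} also gives
\begin{equation}\label{far}
\int_{r_0}^{R+2}r\,d\bt\le C.
\end{equation}
Put $M=\int_{r_0}^{R+1}\rho\,d\bt$. We integrate by parts and use \eqref{decay}, \eqref{far} and $\rho(R/2)=p^{1/4}$. This gives
\begin{equation}\label{near}
\int_{r_0}^{R/2}\rho\,d\bt\le CR^7(p^{7/4}+\e^2),\qquad M\le CR^7(p+\e^2).
\end{equation}

\medskip\noindent\textbf{Step 3: the inner part.} Apply Theorem \ref{graph}, with $C\e$ in place of $\e$. Along a subsequence, the abstract graph is fixed, and so is the vertex $v(j)$ located at $a_j$. Let $U$ be the set of all $z=(z_v)$ such that $|z_v|<r_*+2$, $|z_{v(j)}|>r_*-1$, and $0<|z_v-z_{v'}|<2\ell$ for adjacent vertices. On $U$ define
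\[G(z)=\sum_{E=vv'}d_g(z_v,z_{v'})+\sum_j\psi(|z_{v(j)}|)-F_0,\qquad\omega_j(z)=\frac{z_{v(j)}}{|z_{v(j)}|}.\]
These functions are analytic and subanalytic. We evaluate them at the configuration given by Theorem \ref{graph}. By \eqref{len} and Step 1, $G\to0$. By \eqref{bal},
\begin{equation}\label{dG}
\nabla_{z_v}G=\rho(r_0)\sum_{j:\,v(j)=v}(\nu_j-\omega_j)+O(\e).
\end{equation}
By \eqref{decay}, $|\nabla G|\le CR^3(p+\e)$. Theorem \ref{loj} now gives
\begin{equation}\label{core}
|G|\le(p+\e)^{1+\theta}.
\end{equation}
We take $\theta<1/4$, and so small that Lemma \ref{field} also holds with it.

\medskip\noindent\textbf{Step 4: the length of the ends.} Let $q=\psi/\rho$. Then $q'-rq/2=-1$ and $2/r-4/r^3\le q\le2/r$. So $q/r-q'\le4/r^2$. For $X=q(|x|)\,x/|x|$,
\[\tau\cdot\p_\tau X-\frac{x\cdot X}2=-1+\Big(\frac qr-q'\Big)\sin^2\alpha,\qquad|\varphi\cdot X|\le|\varphi|^2+\frac{\sin^2\alpha}{r^2}.\]
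Let $\chi(|x|)$ be a cutoff that decreases from 1 to 0 on $[R+1,R+2]$. The region $|x|>R+1$ contributes at most $CR^2\rho(R+1)\le pe^{-R/4}$ to $F$. We apply \eqref{wfv} to $\chi X$ and use $f(r_0)\le N$, to get
\[\int_{|x|>r_0}\rho\,d\mu\le N\psi(r_0)+5\int_{r_0}^{R+1}\frac\rho{r^2}\,d\bt+\e^2+Cpe^{-R/4}.\]
Combining this with \eqref{len}, \eqref{near} and \eqref{core}, we obtain
\begin{equation}\label{excess}
F-F_0\le C\big(M/R^2+(p+\e)^{1+\theta}+pe^{-R/4}\big).
\end{equation}
If $p\le\e^{5/4}$, then \eqref{near} and \eqref{excess} imply \eqref{goal}.

From now on, let $p>\e^{5/4}$. Then $R<\overline R$. So $D>\frac12$ at radii just beyond $R$, and $N\ge1$. By \eqref{decay}, $D\le o(1)$ on $(R-2,R-1)$. The right inequality of \eqref{ode} shows that $R\,\bt([R-2,R+1/R])\ge\frac14$. Therefore
\begin{equation}\label{lower}
M\ge c\,p/R.
\end{equation}

\medskip\noindent\textbf{Step 5: spreading the ends.} Let $\cal A$ be the part of $\spt\mu$ where $r_0\le|x|\le R+2$, and write $\omega=x/|x|$. By \eqref{decay}, $\bt([r_0,R/2])\le CR^5p$. By \eqref{far}, $\bt([R/2,R+2])\le C/R$. Since $\mu({\cal A})\le CR$, the Cauchy--Schwarz inequality gives
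\[\int_{\cal A}\frac{\sin\alpha}{|x|}\,d\mu<\frac{C_3}R.\]
By the area formula, the function $\min_j|\omega-\omega_j|$ omits on $\cal A$ some value $s\in(C_3/R,2C_3/R)$. Each component $O$ of $\bigcup_jB(\omega_j,s)$ has diameter at most $\sigma:=4NC_3/R$. The set ${\cal A}_O={\cal A}\cap\{\omega\in O\}$ is open and closed in $\cal A$, and so is the remainder ${\cal A}'={\cal A}\setminus\bigcup_O{\cal A}_O$. Hence \eqref{ode} and \eqref{wfv} hold for each of these sets separately.

The remainder has flux 0 at $r_0$, and nonnegative flux afterwards. By \eqref{ode}, its measure $\bt'$ satisfies $\bt'([r_0,r])\le r\e^2/\rho(r)$. So it contributes at most $CR^3\e^2$ to $M$.

By \eqref{core}, $|G|\le\sigma$. Let $\zeta$ be given by Lemma \ref{field}, and let $\xi_j=d\omega_j(\zeta)$. Then $\xi_j\perp\omega_j$ and $|\xi_j|\le\sigma^\theta$. Fix a component $O$. On the points $\omega_j\in O$, the map $\omega_j\mapsto\omega_j-\sqrt\sigma\,\xi_j$ is well defined and $(1-\sqrt\sigma/2)$-Lipschitz. By Kirszbraun's theorem it extends to a map $\Psi:\R^n\to\R^n$ with the same constant. Set $Y=(\mathrm{id}-\Psi)/\sqrt\sigma$. Then
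\[Y(\omega_j)=\xi_j\ \ (\omega_j\in O),\qquad(Y(x)-Y(x'))\cdot(x-x')\ge\tfrac12|x-x'|^2,\qquad\operatorname{Lip}Y\le2/\sqrt\sigma.\]
In particular $|Y|\le3\sigma^\theta$ on $O$. By mollifying and passing to the limit in \eqref{spreadeq} below, we may treat $Y$ as smooth.

Consider the field $X=|x|\big(Y(\omega)-(Y(\omega)\cdot\omega)\omega\big)$. It is orthogonal to $x$, and $X(a_j)=r_0\xi_j$ for $\omega_j\in O$. With $\tau'=\tau-(\tau\cdot\omega)\omega$, we have on ${\cal A}_O$
\[\tau\cdot\p_\tau X=\tau'\cdot DY\tau'-(Y\cdot\omega)|\tau'|^2\ge\tfrac14\sin^2\alpha .\]
Also $\int_{{\cal A}_O}\rho|X|^2d\mu\le C\sigma^{2\theta}$. So \eqref{wfv}, applied to $\chi X$ on ${\cal A}_O$, gives
\begin{equation}\label{spreadeq}
\frac14\int_{{\cal A}_O}\chi\rho\sin^2\!\alpha\,d\mu\le-\rho(r_0)\sum_{\omega_j\in O}r_0\,\nu_j\cdot\xi_j+C\e\sigma^\theta+Cpe^{-R/4}.
\end{equation}

We sum over $O$. To estimate the boundary terms, write $\zeta_{v(j)}=r_0\xi_j+(\zeta_{v(j)}\cdot\omega_j)\omega_j$ in \eqref{dG}. This gives
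\[\rho(r_0)\sum_jr_0\,\nu_j\cdot\xi_j=dG(\zeta)+O\big(D(r_0)+\e\sigma^\theta\big).\]
By Lemma \ref{field} and \eqref{core}, $|dG(\zeta)|\le CR(p+\e)^{1+\theta}$. By \eqref{decay}, $D(r_0)\le CR^5(p+\e)^2$. Altogether,
\begin{equation}\label{upper}
M\le C\big(\e R^{-\theta}+R(p+\e)^{1+\theta}+pe^{-R/4}\big).
\end{equation}

Compare this with \eqref{lower}. The quantities $Rp^{1+\theta}$ and $pe^{-R/4}$ are $o(p/R)$, and $R\e^{1+\theta}=o(\e)$. Hence $p\le CR\e$. It follows that $R^2=4|\log p|\ge|\log\e|$, and that the last two terms in \eqref{upper} and in \eqref{excess} are $O(\e R^{-3})$. So $M\le C\e R^{-\theta}$, and $F-F_0\le C\e R^{-2-\theta}$. This proves \eqref{goal}.
\end{proof}

\section{Uniqueness of tangent flows in $\R^n$}

\begin{thm}\label{euclid}
Let $(\mu_t)_{t_*<t<t_0}$ be a 1-dimensional integral Brakke flow with bounded forcing in $\Omega\subset\R^n$, and let $x_0\in\Omega$. Then the rescaled flow $\mu^s$ converges to a shrinker as $s\to\infty$.
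\end{thm}

\begin{proof}
We change variables in Definition \ref{brakke}, take $u=\chi\rho$ with $\chi\ge0$, and use \eqref{fv} with $X=ux/2$. This gives Huisken's formula
\begin{equation}\label{huisken}
\Big[\int\chi\rho\,d\mu^s\Big]_{s_1}^{s_2}\le\int_{s_1}^{s_2}\!\!\int\rho\big((\nabla\chi-\chi\varphi)\cdot(\varphi+b^s)+\p_s\chi\big)\,d\mu^s\,ds,
\end{equation}
where the rescaled forcing satisfies $|b^s|\le Ce^{-s/2}$. When $\chi=\eta^2$,
\[(\nabla\chi-\chi\varphi)\cdot(\varphi+b^s)\le-\tfrac12\chi|\varphi|^2+C|\nabla\eta|^2+Ce^{-s}\chi.\]

First use this formula centered at $(x_0,t_0+r^2)$, with a cutoff that is fixed in the original variables. The error terms are integrable in $s$, uniformly in $r$. We obtain the standard bound $\mu_t(B(x_0,r))\le\Lambda r$ for $\sqrt{t_0-t}\le r\le c$. In other words, $\mu^s(B_r)\le\Lambda r$ for $1\le r\le ce^{s/2}$.

Next let $\eta_0$ be a cutoff equal to 1 on $B_1$ and supported in $B_2$. Take $\chi=\eta_0(x/s)^2$, and set
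\[F(s)=\int\chi\rho\,d\mu^s,\qquad\e(s)^2=e^{-s}+\int\chi\rho|\varphi|^2d\mu^s.\]
The derivatives of $\chi$ are supported where $\rho\le e^{-s^2/4}$. So, for a suitable $C_0$ and large $s$, the function $F(s)+C_0e^{-s}$ decreases to a limit $F_0$. The difference ${\cal E}(s)=F(s)+C_0e^{-s}-F_0$ is positive, and ${\cal E}'\le-\e^2/2$ almost everywhere.

Let $\delta$ be given by Theorem \ref{grad}. For almost every large $s$ with $\e(s)<\delta$, that theorem applies with $L=s$. Since $e^{-s}\le\e^2$, it gives ${\cal E}\le C\e|\log\e|^{-1-\delta}$. We deduce that
\[\e\ge c\,{\cal E}\,|\log{\cal E}|^{1+\delta}\quad\mbox{for almost every large }s.\]
Indeed, this is clear if $\e\ge\sqrt{\cal E}$. Otherwise $\e<\delta$ and $|\log\e|\ge\frac12|\log{\cal E}|$.

The function $|\log{\cal E}|^{-\delta}$ is therefore positive and decreasing, with derivative at most $-c\,\e$ almost everywhere. Hence
\[\int^\infty\e(s)\,ds<\infty.\]

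Finally, let $0\le\chi\in C_c^1(\R^n)$ be independent of $s$. For large $s_1$, the right side of \eqref{huisken} is at most $C_\chi\int_{s_1}^{s_2}\e\,ds$. So $\int\chi\rho\,d\mu^s+C_\chi\int_s^\infty\e$ is nonincreasing and nonnegative, and it converges. Thus $\mu^s$ converges to a Radon measure. Along a sequence of times with $\e(s)\to0$, Allard's compactness theorem shows that this measure is a shrinker.
\end{proof}

\section{Generalization to Riemannian manifolds}

A Brakke flow in a Riemannian manifold $M$ is defined as in Definition \ref{brakke}, with $b=0$, and with the gradient and the curvature $H_M$ of $M$.

\begin{proof}[Proof of Theorem \ref{main}]
By Nash's theorem, a neighborhood of $x_0$ is isometric to a closed submanifold of an open subset of some $\R^n$. We may assume that its second fundamental form $\mathrm{II}$ is bounded. The Euclidean curvature of $\mu_t$ is $H=H_M+\mathrm{II}(\tau,\tau)$. Put $b=-\mathrm{II}(\tau,\tau)$. This field is bounded and normal to $M$, so
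\[(\nabla u-uH)\cdot(H+b)=(\nabla^Mu-uH_M)\cdot H_M .\]
Hence $(\mu_t)$ is a Euclidean Brakke flow with bounded forcing, and Theorem \ref{euclid} applies. The exponential map of $M$ at $x_0$ agrees to first order with the inclusion of $T_{x_0}M$ in $\R^n$. So the dilations taken in normal coordinates have the same limit.
\end{proof}

\begin{thebibliography}{99}
\bibitem{All72} W. K. Allard, On the first variation of a varifold, Ann. of Math. 95 (1972).
\bibitem{AA76} W. K. Allard and F. J. Almgren, The structure of stationary one dimensional varifolds with positive density, Invent. Math. 34 (1976).
\bibitem{AV95} S. B. Angenent and J. J. L. Vel\'azquez, Asymptotic shape of cusp singularities in curve shortening, Duke Math. J. 77 (1995).
\bibitem{Bra78} K. A. Brakke, The motion of a surface by its mean curvature, Princeton University Press, 1978.
\bibitem{CS21} O. Chodosh and F. Schulze, Uniqueness of asymptotically conical tangent flows, Duke Math. J. 170 (2021).
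\bibitem{CM15} T. H. Colding and W. P. Minicozzi II, Uniqueness of blowups and \L ojasiewicz inequalities, Ann. of Math. 182 (2015).
\bibitem{DS11} C. De Lellis and E. Spadaro, $Q$-valued functions revisited, Mem. Amer. Math. Soc. 211 (2011).
\bibitem{DM96} L. van den Dries and C. Miller, Geometric categories and o-minimal structures, Duke Math. J. 84 (1996).
\bibitem{Hui90} G. Huisken, Asymptotic behavior for singularities of the mean curvature flow, J. Differential Geom. 31 (1990).
\bibitem{Ilm95} T. Ilmanen, Singularities of mean curvature flow of surfaces, preprint, 1995.
\bibitem{Kur98} K. Kurdyka, On gradients of functions definable in o-minimal structures, Ann. Inst. Fourier 48 (1998).
\bibitem{Lia18} X. Liang, Unique tangent behavior for 1-dimensional stationary varifolds, arXiv preprint, 2018.
\bibitem{MNPS} C. Mantegazza, M. Novaga, A. Pluda and F. Schulze, Evolution of networks with multiple junctions, Ast\'erisque 452 (2024).
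\bibitem{PP22} A. Pluda and M. Pozzetta, On the uniqueness of nondegenerate blowups for the motion by curvature of networks, arXiv preprint.
\bibitem{PP24} A. Pluda and M. Pozzetta, \L ojasiewicz--Simon inequalities for minimal networks: stability and convergence, Math. Ann. 389 (2024).
\bibitem{Sch14} F. Schulze, Uniqueness of compact tangent flows in mean curvature flow, J. Reine Angew. Math. 690 (2014).
\bibitem{Sim83a} L. Simon, Asymptotics for a class of non-linear evolution equations, with applications to geometric problems, Ann. of Math. 118 (1983).
\bibitem{Sim83} L. Simon, Lectures on geometric measure theory, Australian National University, 1983.
\bibitem{Ton19} Y. Tonegawa, Brakke's mean curvature flow: an introduction, Springer, 2019.
\bibitem{TW16} Y. Tonegawa and N. Wickramasekera, The blow up method for Brakke flows: networks near triple junctions, Arch. Ration. Mech. Anal. 221 (2016).
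\end{thebibliography}

\end{document}
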